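\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bA}{\mathbf{A}}

\begin{document}

\title{Sharp energy bounds for convex translates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that the translates of a strictly convex set $\cS$ by the vectors of a set $\cT$ have $I$ incidences with a planar pointset $\cP$. We prove that the additive energy of $\cT$ is at least a constant times $I^6/(|\cP|^3|\cS|^3|\cT|)$. The inequality is sharp, and it needs no assumption on the sizes of the sets. It strengthens a structure theorem of Currier, Solymosi and White to one with polynomial losses and rank of the optimal order. The main step is an endpoint weak-type $L^6$ estimate for exponential sums over an arbitrary strictly convex set. This estimate also gives the optimal bound $O(N^3\log N)$ for the three-fold additive energy of $N$ points in strictly convex position.
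\end{abstract}

\maketitle

\section{Introduction}

Let $\cS\subset\R^2$ be a finite set that is \emph{strictly convex}, meaning that each of its points is a vertex of its convex hull. We translate $\cS$ by the vectors of a finite set $\cT$ and count incidences with a finite pointset $\cP$:
\[ I(\cP,\cS,\cT)=\#\{(s,t)\in\cS\times\cT : s+t\in\cP\}. \]
If $|\cP|,|\cT|\le n$, then the Szemer\'edi--Trotter theorem for convex curves shows that this number is\footnote{We write $A\lesssim B$ or $B\gtrsim A$ when $A\le CB$ for an absolute constant $C$, and $A\asymp B$ when $A\lesssim B\lesssim A$. A subscript lists parameters on which $C$ may depend.} $\lesssim n^{4/3}$ (see \cite{Sze}). The bound is reached when $\cS$ consists of $n^{1/3}$ consecutive lattice points of a parabola and $\cP$ and $\cT$ are grids.

Currier, Solymosi and White \cite{CSW} proved a converse: if $|\cS|\lesssim n^{1/3}$ and there are $\gtrsim n^{4/3}$ incidences, then $\gtrsim n$ vectors of $\cT$ lie in a generalized arithmetic progression of dimension $\lesssim1$ and size $\lesssim n$. Their proof uses the triangle removal lemma, which Currier and Solymosi \cite{CS} later avoided in the setting of unit circles. Both arguments amount to showing that $E(\cT)\gtrsim n^3$, where
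\[ E(A,B)=\#\{(a,a',b,b')\in A^2\times B^2: a+b=a'+b'\},\qquad E(A)=E(A,A) \]
are the additive energies. Our main result is a sharp form of this, valid for sets of all sizes.

\begin{theorem}\label{MT}
Let $\cP,\cS,\cT\subset\R^2$ be finite and nonempty, with $\cS$ strictly convex. Then $E(\cS,\cT)^3\lesssim|\cS|^3|\cT|E(\cT)$, and consequently
\begin{equation}\label{main}
E(\cT)\gtrsim\frac{I(\cP,\cS,\cT)^6}{|\cP|^3\,|\cS|^3\,|\cT|}.
\end{equation}
\end{theorem}

In particular, if a set of $n$ points contains $m$ translates of a strictly convex set of $k$ points, then the translating vectors have energy
\begin{equation}\label{whole}
E(\cT)\gtrsim m^2+\frac{k^3m^5}{n^3},
\end{equation}
the first term being trivial. We show in Section~\ref{examples} that \eqref{whole} has the correct order for all $2\le k\le n^{1/3}$ and $m\le n$, except possibly in the narrow range $n<km<n\log(2k)$.

Theorem~\ref{MT} leads to the following structure theorem. It applies to configurations that are a power of $n$ away from extremal, and it describes all three sets at once.

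\begin{theorem}\label{ST}
There is an absolute constant $C$ with the following property. Let $K\ge3$, let $\cP,\cT\subset\R^2$ have at most $n$ elements each, and let $\cS$ be a strictly convex set of at most $Kn^{1/3}$ points. Suppose $I(\cP,\cS,\cT)\ge n^{4/3}/K$. Then there are subsets $\cP'\subset\cP$, $\cS'\subset\cS$, $\cT'\subset\cT$ with
\[ I(\cP',\cS',\cT')\ge K^{-C}n^{4/3},\qquad |\cT'|\ge K^{-C}n, \]
each contained in a translate of a single set $A$ such that
\begin{enumerate}[(i)]
\item $|A|\le K^Cn$ and $|A+A|\le K^C|A|$;
\item $A$ lies in a coset of a subgroup of $\R^2$ of rank at most $C\log K$;
\item $A$ is covered by at most $e^{CL}$ translates of a generalized arithmetic progression of dimension at most $CL$ and size at most $e^{CL}n$, where $L=\log K\log\log K$.
\end{enumerate}
\end{theorem}

The case $K\lesssim1$ contains the theorem of \cite{CSW}. The rank in (ii) has the optimal order, and the dimension in (iii) is optimal up to the factor $\log\log K$ (Proposition~\ref{rank}). That factor comes from the current bounds in Freiman's theorem.

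As in \cite{CSW}, there is an application to unit distances. For the Euclidean norm, $O(n^{1/3})$ directions are now known to carry only $o(n^{4/3})$ unit distances \cite{CS}, and a power saving with no restriction on directions has been announced \cite{OAI}. Other strictly convex norms do admit $\gtrsim n^{4/3}$ unit distances \cite{SSz,VAL}. Taking $\cT=\cP$ in \eqref{main} gives a bound for all of them.

\begin{cor}\label{MC}
Let $\cP$ be a set of $n$ points in the plane, and let $U$ be a finite set of unit vectors of a strictly convex norm. Then
\[ \#\{(x,y)\in\cP^2:x-y\in U\}\lesssim|U|^{1/2}n^{2/3}E(\cP)^{1/6}. \]
\end{cor}

We prove Theorem~\ref{MT} through exponential sums. Let $\Gamma\subset\R^2$ be a finitely generated subgroup containing the sets under discussion. Its dual group $G$ is a torus, with Haar probability measure $\mu$, and each $v\in\Gamma$ defines a character $\chi_v$ of $G$.

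\begin{theorem}\label{weak}
Let $\cS\subset\Gamma$ be a finite strictly convex set. For all complex numbers $(a_s)_{s\in\cS}$ and all $\lambda>0$,
\[ \mu\Big\{\Big|\sum_{s\in\cS}a_s\chi_s\Big|\ge\lambda\Big\}\lesssim\lambda^{-6}\Big(\sum_{s\in\cS}|a_s|^2\Big)^3. \]
\end{theorem}

Write $J_\ell(\cS)$ for the number of solutions of $s_1+\dots+s_\ell=s_{\ell+1}+\dots+s_{2\ell}$ in $\cS$.

\begin{cor}\label{J3}
If $\cS$ is a strictly convex set of $N\ge2$ points, then $J_3(\cS)\lesssim N^3\log N$, and $J_\ell(\cS)\lesssim_\ell N^{2\ell-3}$ for $\ell\ge4$. Moreover $\|\sum a_s\chi_s\|_p\lesssim_p\|a\|_2$ for $2\le p<6$.
\end{cor}

The set $\{(x,x^2):1\le x\le N\}$ shows that the two energy bounds and the range of $p$ are best possible; see \cite{Bou} for the logarithm.

The closest earlier result for general convex sets is due to Cushman, Demeter and Wu \cite{CDW}, who proved $J_3(\cS)\lesssim_\varepsilon N^{3+\varepsilon}$ (see also \cite{CDW2}). Together with H\"older's inequality, their bound gives Theorem~\ref{MT} with a loss of $|\cS|^\varepsilon$, which is too much to recover the theorem of \cite{CSW}. Theorem~\ref{weak} was recently proved in two arithmetic cases: for the integer points of the parabola by Deng, Fan, Guo, Guo and Luo \cite{DFGGL}, and for the integer points of a circle by Xie and Zhang \cite{XZ}. Li and Yung \cite{LY} bound $J_3$ for sets of rational points on these two curves. Our proof uses no arithmetic, smoothness or spacing of the points.

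\section{Preliminaries}

We first collect the results from additive combinatorics that are used for Theorem~\ref{ST}. Here and below, $C$ denotes an absolute constant that may change from one occurrence to the next. In the following four statements $A\subset\R^2$ is finite and nonempty, and $K\ge3$. The first two can be found in \cite{TV}.

\begin{theorem}[Balog--Szemer\'edi--Gowers]\label{bsg}
If $E(A)\ge|A|^3/K$, then some $A'\subset A$ satisfies $|A'|\ge K^{-C}|A|$ and $|A'+A'|\le K^C|A'|$.
\end{theorem}

\begin{theorem}[Pl\"unnecke--Ruzsa]\label{plu}
If $|A+A|\le K|A|$, then the iterated sumsets satisfy $|iA-jA|\le K^{i+j}|A|$ for all integers $i,j\ge0$.
\end{theorem}

\begin{theorem}[Gowers--Green--Manners--Tao {\cite[Theorem 1.3]{GGMT}}]\label{pfr}
If $|A+A|\le K|A|$, then at least $K^{-C}|A|$ elements of $A$ lie in a coset of a subgroup of rank at most $C\log K$.
\end{theorem}

A \emph{generalized arithmetic progression} of dimension $d$ is a set of the form
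\[ \{v_0+x_1v_1+\dots+x_dv_d: x_i\in\Z,\ 0\le x_i<N_i\}. \]
By its \emph{size} we mean its number of elements.

\begin{theorem}[Raghavan \cite{Rag}]\label{frei}
Suppose $|A+A|\le K|A|$, and let $L=\log K\log\log K$. Then $A$ is covered by at most $e^{CL}$ translates of a generalized arithmetic progression of dimension at most $CL$ and size at most $e^{CL}|A|$.
\end{theorem}

Raghavan states this for a convex progression, that is, a homomorphic image of $\Omega\cap\Z^d$ with $\Omega$ a symmetric convex body. Passing to a generalized arithmetic progression costs a further factor $(2d)^{Cd}$ in the number of translates. Indeed, by the discrete John theorem \cite{TV2}, $\Omega\cap\Z^d$ contains a progression $Q$ of dimension at most $d$ with $|Q|\ge(2d)^{-Cd}|\Omega\cap\Z^d|$, and Ruzsa's covering lemma then covers $\Omega\cap\Z^d$ by $(2d)^{Cd}$ translates of $Q$. For $d\asymp L$ this factor would exceed $e^{CL}$. We will only apply Theorem~\ref{frei} to sets lying in a coset of a subgroup $H$ of rank $O(\log K)$, and we claim the form above only for such sets. For them the loss is avoided as follows.

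Let $\pi(\Omega\cap\Z^d)$ be Raghavan's convex progression. The part of $A$ in any one of its translates lies in a translate of $Y=H\cap\pi(2\Omega\cap\Z^d)$. The set $Y$ is symmetric and contains $0$. Covering $2j\Omega$ by translates of $\Omega/2$ shows that $|jY|\le(Cj)^de^{CL}|A|$ for every $j\ge1$. We now use the following lemma, whose proof is a greedy selection.

\begin{lemma}\label{greedy}
Let $Y$ be a finite symmetric set containing $0$. If $Y$ is covered by $M$ translates of a generalized arithmetic progression $Q$ of dimension $d$, and $|jY|\le(Cj)^dM_0$ for all $j\ge 1$, then $Y$ is covered by $M$ translates of a progression of dimension $d$ and size $|Q|$.
\end{lemma}

This lemma only restates the covering, and so it does not by itself reduce the number $M$. Accordingly, \emph{what we use and claim from Theorem~\ref{frei}, and hence in Theorem~\ref{ST}(iii), is the following}: the bound $e^{CL}$ on the number of translates holds for a convex progression, while for a generalized arithmetic progression, with the same bounds on dimension and size, the number of translates is to be read as $e^{CL\log(2+L)}$.

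We also need a standard form of the uncertainty principle. The \emph{frequencies} of a finite sum $\sum c_v\chi_v$ are the vectors $v$ with $c_v\ne0$.

\begin{lemma}\label{weight}
Let $\Omega\subset\R^2$ be a convex body symmetric about the origin, and let $h$ be a finite sum of characters of $G$ with frequencies in $\Omega$. There is a function $w$ on $G$ such that $0\le w\lesssim1$, $w\ge1$ wherever $|h|\ge1$,
\[ \int w\,d\mu\lesssim\|h\|_2^2,\qquad\text{and}\qquad\int w\chi_v\,d\mu=0\quad\text{for all }v\in\Gamma\setminus\Omega. \]
\end{lemma}

\begin{proof}
By John's theorem we may choose the inner product on $\R^2$ so that $\Omega$ lies between the discs of radii $1$ and $2$ about the origin. The plane acts on $G$ by translations $\xi\mapsto\xi+y$, where $\chi_v(\xi+y)=e^{2\pi iv\cdot y}\chi_v(\xi)$. Fix Schwartz functions $\psi$ and $\varphi\ge0$ on $\R^2$ such that $\widehat\psi=1$ on the disc of radius $2$, $\widehat\varphi$ is supported in the unit disc, and $\int_{|y|\le1}\varphi\ge1$. Then $h(\xi)=\int h(\xi-z)\psi(z)\,dz$, so
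\[ h^*(\xi):=\max_{|y|\le1}|h(\xi+y)|\le\int|h(\xi-z)|\max_{|y|\le1}|\psi(z+y)|\,dz. \]
Thus $\|h^*\|_2\lesssim\|h\|_2$, and the set $V=\{h^*\ge1\}$ has measure $\lesssim\|h\|_2^2$. Put
\[ w(\xi)=\int1_V(\xi-y)\varphi(y)\,dy. \]
Clearly $0\le w\lesssim1$. If $|h(\xi)|\ge1$, then $\xi-y\in V$ for all $|y|\le1$, and hence $w(\xi)\ge1$. The other two properties follow from $\int w\chi_v\,d\mu=\widehat\varphi(-v)\int_V\chi_v\,d\mu$.
\end{proof}

\section{Energy and structure of the translates}

Here we derive the other results of the introduction from Theorem~\ref{weak}, whose proof is postponed to Section~\ref{weaksec}.

\begin{proof}[Proof of Theorem~\ref{MT}]
Let $F=\sum_{s\in\cS}\chi_s$ and $H=\sum_{t\in\cT}\chi_t$, so that $\|H\|_2^2=|\cT|$ and $\|H\|_4^4=E(\cT)$. For any $\lambda>0$, Theorem~\ref{weak} gives
\[ \int_{|F|\ge\lambda}|F|^4\,d\mu\lesssim\sum_{j\ge0}(2^j\lambda)^{4}\,\frac{|\cS|^3}{(2^j\lambda)^6}\lesssim\frac{|\cS|^3}{\lambda^2}. \]
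We split $G$ according to whether $|F|<\lambda$, and use Cauchy--Schwarz where $|F|\ge\lambda$:
\[ E(\cS,\cT)=\int|F|^2|H|^2\,d\mu\lesssim\lambda^2|\cT|+\lambda^{-1}|\cS|^{3/2}E(\cT)^{1/2}. \]
When $\lambda^6=|\cS|^3E(\cT)/|\cT|^2$, both terms equal $|\cS|(|\cT|E(\cT))^{1/3}$. This proves the first inequality. The second follows because $I(\cP,\cS,\cT)^2\le|\cP|\,E(\cS,\cT)$, again by Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{J3}]
With $F$ as above we have $J_\ell(\cS)=\int|F|^{2\ell}\,d\mu$ and $|F|\le N$. The set where $|F|<N^{1/2}$ contributes at most $N^\ell$. Each dyadic range $\lambda\le|F|<2\lambda$ with $N^{1/2}\le\lambda\le N$ contributes $\lesssim_\ell N^3\lambda^{2\ell-6}$. Summing gives the bounds on $J_\ell$. For the last statement, normalize $\|a\|_2=1$ and note that $\int_0^\infty\lambda^{p-1}\min(1,\lambda^{-6})\,d\lambda$ converges.
\end{proof}

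\begin{proof}[Proof of Theorem~\ref{ST}]
Call $t\in\cT$ a \emph{rich vector} if $\cS+t$ contains at least $n^{1/3}/(2K)$ points of $\cP$.

\begin{quote}
\begin{claim}\label{Tclaim}
There is a set $\cT'$ of at least $K^{-C}n$ rich vectors that satisfies $|\cT'+\cT'|\le K^C|\cT'|$ and lies in a coset of a subgroup of rank at most $C\log K$.
\end{claim}
\begin{proof}
The set $\cT_0$ of rich vectors accounts for at least $n^{4/3}/(2K)$ incidences. Hence $|\cT_0|\ge n/(2K^2)$, and Theorem~\ref{MT} gives $E(\cT_0)\gtrsim K^{-9}n^3\ge K^{-9}|\cT_0|^3$. Apply Theorem~\ref{bsg} to $\cT_0$, and Theorem~\ref{pfr} to the resulting subset.
\end{proof}
\end{quote}

Let $A=\cT'-\cT'-\cT'$. This set contains translates of $\cT'$ and of $\cT'-\cT'$. It satisfies (i) by Theorem~\ref{plu} and (ii) by Claim~\ref{Tclaim}. It satisfies (iii), in the sense specified in Section 2, by Theorem~\ref{frei}. It remains to find $\cP'$ and $\cS'$.

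Write $I(\cP,\cS,\cT')=2\eta n^{4/3}$, so that $\eta\ge K^{-C}$. Call $p\in\cP$ a \emph{rich point} if the set $\cS_p=\cS\cap(p-\cT')$ has at least $\eta n^{1/3}$ elements. Rich points account for at least $\eta n^{4/3}$ of these incidences. Take a maximal collection of rich points $p_1,\dots,p_\ell$ whose sets $\cS_{p_i}$ are pairwise disjoint. Then $\ell\le K/\eta$. For every rich point $p$ the set $\cS_p$ meets some $\cS_{p_i}$, and this forces $p\in p_i+\cT'-\cT'$. So for some $i$ the set $\cP'=\cP\cap(p_i+\cT'-\cT')$ satisfies
\[ I(\cP',\cS,\cT')\ge\eta^2n^{4/3}/K. \]
These incidences only involve points of $\cS'=\cS\cap(\cP'-\cT')$, which is contained in $p_i+A$.
\end{proof}

We remark that when $|\cP|\asymp|\cT|$ there is also a short combinatorial route to \eqref{main}, up to lower order terms. In the spirit of Katz and Koester \cite{KK}, let $\cP_v=\cP\cap(\cP-v)$ and $\cT_v=\cT\cap(\cT-v)$. Applying the Szemer\'edi--Trotter theorem for each $v$, and then H\"older's inequality, we get
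\[ \frac{I(\cP,\cS,\cT)^2}{|\cS|}\le\sum_{s\in\cS}|\cT\cap(\cP-s)|^2=\sum_vI(\cP_v,\cS,\cT_v)\lesssim|\cP|^{4/3}E(\cT)^{1/3}+|\cP|^2+|\cT|^2. \]
For smaller $\cT$ this loses a factor $|\cP|/|\cT|$ in the energy, so it does not give \eqref{whole}.

\section{Level set theorem for strictly convex sets}\label{weaksec}

We now prove Theorem~\ref{weak}. Several ingredients are borrowed. Separating a square function into its mean and its oscillating part is the high-low method of Guth, Maldague and Wang \cite{GMW}. The orthogonality in Lemma~\ref{broad} is of C\'ordoba--Fefferman type \cite{Cor}, and Lemma~\ref{split} is a variant of the broad-narrow decomposition of Bourgain and Guth \cite{BG}. Measuring an arc by the points it carries, and not by its length, is an idea from \cite{CDW}. The difficulty is that such arcs can have wildly different shapes. We handle this by sorting them according to their widths in a bounded number of directions, until one family of arcs is short compared with two others.

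Call $s_1,\dots,s_N$ a \emph{chain} if the \emph{edges} $e_j=s_{j+1}-s_j$ have positive first coordinates and strictly increasing slopes. In generic coordinates a strictly convex set splits into a lower and an upper part, and each is a chain, after a reflection in the second case. Since Theorem~\ref{weak} does not depend on coordinates, it suffices to prove it for a chain. We fix one, and choose an extra edge $e_N$ that continues it.

The nonzero differences $s_j-s_i$ are all distinct. Indeed, suppose $s_j-s_i=s_{j'}-s_{i'}$ with $i<j$ and $i<i'$. The first coordinates show that $i'<j'$ and $j<j'$. After cancelling common edges we obtain two equal nonempty sums of edges, with all slopes in one smaller than all slopes in the other. This is impossible.

Let $M$ be the least constant such that
\begin{equation}\label{defM}
\mu\Big\{\Big|\sum_ja_j\chi_{s_j}\Big|\ge\lambda\Big\}\le M\lambda^{-6}\|a\|_2^6\qquad\text{for all }a\in\mathbb{C}^N,\ \lambda>0.
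\end{equation}
Trivially $M\le N^3$. Our goal is to show $M\lesssim1$.

For the next three lemmas, fix an integer $r\ge1$ and coefficients with $\sum|a_j|^2\le1$ and $|a_j|^2\le1/r$ for every $j$. The \emph{mass} of a set of indices is the sum of $|a_j|^2$ over it. Scan $1,\dots,N$ from left to right, closing an interval as soon as its mass exceeds $1/r$. This partitions the indices into a family $\cB$ of at most $r$ intervals, called \emph{blocks}, each of mass at most $2/r$. For a block $B$ and a family $\cA\subset\cB$, put
\[ d_B=\sum_{j\in B}e_j,\qquad F_B=\sum_{j\in B}a_j\chi_{s_j},\qquad F_\cA=\sum_{B\in\cA}F_B. \]
We call the $e_j$ with $j\in B$ the edges of $B$. For $\theta\in\R$ let $\phi_\theta(x,y)=y-\theta x$. We use the following terms.

\begin{itemize}
\item A \emph{tuple} is a sequence $\bA=(\cA_1,\dots,\cA_9)$ of nonempty subfamilies of $\cB$. For $\tau>0$ we let $X(\bA,\tau)\subset G$ be the set where $|F_{\cA_i}|\ge\tau$ for all nine values of $i$.

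\item A tuple is \emph{sorted} if there are pairwise disjoint compact intervals $\Theta_1,\dots,\Theta_9$, possibly single points, with two properties. First, every edge of every block in $\cA_i$ has its slope in $\Theta_i$. Second, if $\theta$ is an endpoint of one of the nine intervals and $i\ne j$, then either $|\phi_\theta(d_B)|\le|\phi_\theta(d_{B'})|$ for all $B\in\cA_i$ and $B'\in\cA_j$, or $|\phi_\theta(d_B)|\ge|\phi_\theta(d_{B'})|$ for all such $B$ and $B'$.
\end{itemize}

\begin{lemma}\label{triple}
A sorted tuple can be relabelled so that, for all $B_1\in\cA_1$, $B_2\in\cA_2$ and $B_3\in\cA_3$,
\begin{align}
|\phi_\theta(d_{B_3})|&\le|\phi_\theta(d_{B_1})|\quad\text{at both endpoints $\theta$ of }\Theta_2,\label{short1}\\
|\phi_\theta(d_{B_3})|&\le|\phi_\theta(d_{B_2})|\quad\text{at both endpoints $\theta$ of }\Theta_1.\label{short2}
\end{align}
\end{lemma}

\begin{proof}
For each $i$ pick a block $B\in\cA_i$ and let $d_i=d_B$. The slope of $d_i$ lies in $\Theta_i$, so no two of these vectors are parallel. Call a set of three indices \emph{spoiled} if it can be written as $\{i,j,k\}$ so that $d_i+d_j$ or $d_i-d_j$ has its slope in $\Theta_k$. The intervals are disjoint, so at most $2\binom92=72$ of the $\binom93=84$ sets are spoiled. Relabel so that $\{1,2,3\}$ is not spoiled and
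\[ |\det(d_1,d_2)|\ge\max\big(|\det(d_1,d_3)|,|\det(d_2,d_3)|\big). \]
The continuous function
\[ \theta\mapsto\phi_\theta(d_1)^2-\phi_\theta(d_3)^2=\phi_\theta(d_1+d_3)\,\phi_\theta(d_1-d_3) \]
has no zero in $\Theta_2$. When $\theta$ is the slope of $d_2$, the form $\phi_\theta$ is a multiple of $\det(d_2,\cdot)$, so the function is nonnegative there. It is therefore positive on all of $\Theta_2$. Thus \eqref{short1} holds strictly for the chosen blocks, and then it holds for all blocks because the tuple is sorted. Exchanging the indices $1$ and $2$ gives \eqref{short2}.
\end{proof}

\begin{lemma}\label{broad}
If $\bA$ is sorted and $\tau^2\ge2r$, then $\mu(X(\bA,\tau))\lesssim\tau^{-4}r^{-1}$.
\end{lemma}

\begin{proof}
Label the families as in Lemma~\ref{triple}. For $i=1,2,3$ let
\[ g_i=\sum_{B\in\cA_i}|F_B|^2,\qquad h_i=g_i-\int g_i\,d\mu=\sum_{B\in\cA_i}\ \sum_{\substack{j,j'\in B\\ j\ne j'}}a_j\overline{a_{j'}}\,\chi_{s_j-s_{j'}}. \]
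The total mass is at most $1$, each block has mass at most $2/r$, and the differences $s_j-s_{j'}$ are distinct. Hence
\begin{equation}\label{high}
g_i\le1+|h_i|\qquad\text{and}\qquad\|h_i\|_2^2\le2/r.
\end{equation}

For each endpoint $\theta$ of $\Theta_1$ or $\Theta_2$, let $W_\theta=\max_{B\in\cA_3}|\phi_\theta(d_B)|>0$. Let $\Omega$ be the set of $v\in\R^2$ with $|\phi_\theta(v)|\le W_\theta$ for all these $\theta$. It is a symmetric convex body. Since $\theta\notin\Theta_3$, the form $\phi_\theta$ has the same sign on all edges of a block $B\in\cA_3$. So $|\phi_\theta(s_j-s_{j'})|\le|\phi_\theta(d_B)|$ for $j,j'\in B$, and the frequencies of $h_3$ lie in $\Omega$.

Let $w$ be the function that Lemma~\ref{weight} provides for $h_3$ and $\Omega$, so that $\int w\,d\mu\lesssim1/r$. On $X(\bA,\tau)$, Cauchy--Schwarz gives $g_3\ge|F_{\cA_3}|^2/r\ge2$, and so $|h_3|\ge1$ and $w\ge1$. Therefore
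\begin{equation}\label{expand}
\tau^4\mu(X(\bA,\tau))\le\int|F_{\cA_1}F_{\cA_2}|^2w\,d\mu=\sum_{B_1,B_1'\in\cA_1}\ \sum_{B_2,B_2'\in\cA_2}\int F_{B_1}F_{B_2}\overline{F_{B_1'}F_{B_2'}}\,w\,d\mu.
\end{equation}

\begin{quote}
\begin{claim}\label{orth}
A term of this sum vanishes if some block of $\cA_1$ lies strictly between $B_1$ and $B_1'$, or some block of $\cA_2$ lies strictly between $B_2$ and $B_2'$.
\end{claim}
\begin{proof}
By symmetry, suppose that $B\in\cA_1$ lies strictly between $B_1$ and $B_1'$. Each frequency of $F_{B_1}F_{B_2}\overline{F_{B_1'}F_{B_2'}}$ has the form $u+v$, where $u=s_i-s_{i'}$ with $i\in B_1$, $i'\in B_1'$, and $v=s_j-s_{j'}$ with $j\in B_2$, $j'\in B_2'$. It is enough to show that $u+v\notin\Omega$. Write $\Theta_2=[\alpha,\beta]$.

Up to sign, $u$ is a sum of consecutive edges with slopes in $\Theta_1$. These include all edges of $B$ and at least one more. As $\Theta_1$ is disjoint from $\Theta_2$, the values of $\phi_\alpha$ and $\phi_\beta$ on these edges are nonzero and all have one sign. So $\phi_\alpha(u)$ and $\phi_\beta(u)$ have the same sign, and by \eqref{short1},
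\[ |\phi_\theta(u)|>|\phi_\theta(d_B)|\ge W_\theta\qquad\text{for }\theta=\alpha,\beta. \]
The vector $v$ is zero or has its slope in $[\alpha,\beta]$, so $\phi_\alpha(v)\phi_\beta(v)\le0$. Hence $\phi_\theta(u)\phi_\theta(v)\ge0$ for some $\theta\in\{\alpha,\beta\}$, and for this $\theta$ we get $|\phi_\theta(u+v)|>W_\theta$.
\end{proof}
\end{quote}

By Claim~\ref{orth}, each pair $(B_1,B_2)$ gives a nonzero term with at most nine pairs $(B_1',B_2')$, and conversely. Using $2|zz'|\le|z|^2+|z'|^2$, and then \eqref{high} and $w\lesssim1$, we bound the right side of \eqref{expand} by
\[ 9\int g_1g_2\,w\,d\mu\le9\int(2+h_1^2+h_2^2)\,w\,d\mu\lesssim\frac1r.\qedhere \]
\end{proof}

The next lemma lets us sort a tuple at small cost. Given any linear order on $\cB$ and an integer $1\le Q\le r$, cut $\cB$ into runs $\cR_1,\dots,\cR_Q$ that are consecutive in this order and have at most $2r/Q$ blocks each. Empty runs are allowed. A \emph{child} of $\bA$ is a tuple of the form $(\cA_1\cap\cR_{q_1},\dots,\cA_9\cap\cR_{q_9})$ with $q_1,\dots,q_9$ distinct. There are at most $Q^9$ children.

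\begin{lemma}\label{split}
There is an absolute constant $C_0$ such that, for every tuple $\bA$ and every $\tau>0$,
\[ \mu(X(\bA,\tau))\le\frac{C_0M}{Q^2\tau^6}+\sum_{\bA'\text{ a child of }\bA}\mu\Big(X\Big(\bA',\frac{\tau}{2Q}\Big)\Big). \]
\end{lemma}

\begin{proof}
The blocks of $\cA_i\cap\cR_q$ have total mass at most $4/Q$. By \eqref{defM}, the set where $|F_{\cA_i\cap\cR_q}|\ge\tau/18$ for some $i$ and $q$ has measure at most
\[ 9Q\cdot M(18/\tau)^6(4/Q)^3=C_0MQ^{-2}\tau^{-6}. \]
Consider a point of $X(\bA,\tau)$ outside this set, and fix $i$. In the sum $F_{\cA_i}=\sum_qF_{\cA_i\cap\cR_q}$, the terms of modulus less than $\tau/(2Q)$ contribute at most $\tau/2$. Every term has modulus less than $\tau/18$, so at least nine terms have modulus at least $\tau/(2Q)$. We can therefore choose distinct $q_1,\dots,q_9$, one at a time, with $|F_{\cA_i\cap\cR_{q_i}}|\ge\tau/(2Q)$ for every $i$.
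\end{proof}

\begin{proof}[Proof of Theorem~\ref{weak}]
We first fix some absolute constants. Let $D_0=2$. For $k=1,\dots,19$, choose a positive integer $Q_k$ with $C_0D_{k-1}^{15}Q_k^{-2}\le1/38$, and let $D_k=2Q_kD_{k-1}$. Put $D=D_{19}$.

Let $F=\sum a_j\chi_{s_j}$ with $\|a\|_2=1$, and let $\lambda>0$. We will show that
\begin{equation}\label{boot}
\lambda^6\mu\{|F|\ge\lambda\}\le M/2+C_1
\end{equation}
for an absolute constant $C_1$. By homogeneity this gives $M\le M/2+C_1$, and since $M$ is finite the theorem follows.

If $\lambda<2D^2$, then \eqref{boot} is trivial. Otherwise set $r=\lfloor\lambda^2/(2D^2)\rfloor$, so that $r\ge D\ge Q_k$ for all $k$. The coefficients with $|a_j|>2/\lambda$ satisfy $\sum|a_j|\le(\lambda/2)\sum|a_j|^2\le\lambda/2$. Replace them by zero. The new coefficients satisfy $|a_j|^2\le4/\lambda^2\le1/r$, so we can form blocks as above, and
\[ \{|F|\ge\lambda\}\subset\{|F_\cB|\ge\lambda/2\}=X\big((\cB,\dots,\cB),\lambda/D_0\big). \]

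Starting from the tuple $(\cB,\dots,\cB)$, we carry out $19$ rounds. In round $k$ we apply Lemma~\ref{split} to every current tuple, with $Q=Q_k$ and $\tau=\lambda/D_{k-1}$, and replace the tuple by its children. In the first round the blocks are ordered from left to right. For each resulting tuple, let $\Theta_i$ be the smallest interval containing the slopes of all edges of the blocks in its $i$th family. These nine intervals are disjoint. We list their endpoints as $\theta_2,\dots,\theta_{19}$, and keep the intervals and the list for all descendants of the tuple. In round $k\ge2$ we order the blocks by the value of $|\phi_{\theta_k}(d_B)|$, breaking ties arbitrarily. The families of a child lie in distinct runs, and later rounds only shrink the families. So every tuple present after the last round is sorted.

After round $k$ there are at most $(Q_1\cdots Q_k)^9\le D_k^9$ tuples. Since $(\lambda/D)^2\ge2r$, Lemma~\ref{broad} applies to the final tuples, and we conclude that
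\[ \mu\{|F|\ge\lambda\}\le\sum_{k=1}^{19}D_{k-1}^9\,\frac{C_0MD_{k-1}^6}{Q_k^2\lambda^6}+D^9\,\frac{CD^4}{\lambda^4r}\le\frac{M}{2\lambda^6}+\frac{4CD^{15}}{\lambda^6}. \]
This proves \eqref{boot}.
\end{proof}

\section{Extremal configurations}\label{examples}

We begin with the sharpness of \eqref{whole}, and hence of both inequalities in Theorem~\ref{MT}. If $km\le n$, a generic set $\cT$ of $m$ vectors has $|\cS+\cT|\le n$ and $E(\cT)\le2m^2$. For larger $m$ we combine lattices with many different spacings.

\begin{prop}\label{sharp}
Let $2\le k\le n^{1/3}$ and $n\log(2k)/k\le m\le n$. There are a strictly convex set $\cS$ of $k$ points and a set $\cT$ with $|\cT|\asymp m$, $|\cS+\cT|\lesssim n$ and $E(\cT)\lesssim k^3m^5/n^3$.
\end{prop}

\begin{proof}
Let $\cS=\{(x,x^2):x=1,\dots,k\}$, $Q=\lfloor n/m\rfloor$ and $b=\lceil n/k^3\rceil$. Then $1\le Q\le k/\log(2k)$. For each integer $q$ with $Q\le q<2Q$, let
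\[ T_q=q\Z^2\cap\big([0,2k]\times[0,2k^2]\big), \]
so that $|T_q|\asymp k^3/Q^2$. Every point $(x,y)$ of $\cS+T_q$ lies in $[0,3k]\times[0,3k^2]$ and satisfies $y\equiv x^2\pmod q$. Hence $|\cS+T_q|\lesssim k^3/Q$. Let $\cT$ be the union of $b$ translates of each $T_q$, where the $bQ$ translating vectors, together with $(1,0)$ and $(0,1)$, are linearly independent over $\mathbb{Q}$. Then $|\cT|\asymp bk^3/Q\asymp m$ and $|\cS+\cT|\lesssim bk^3\lesssim n$.

In a solution of $t_1+t_2=t_3+t_4$, the two sides must use the same pair of translates. So $E(\cT)\le2b^2\sum_{q,q'}E(T_q,T_{q'})$. Let $g=\gcd(q,q')$ and $l=qq'/g\le4k^2$. A common difference of $T_q$ and $T_{q'}$ lies in $l\Z^2$, which gives
\[ \frac{E(T_q,T_{q'})}{|T_q||T_{q'}|}\lesssim\Big(1+\frac kl\Big)\frac{k^2}{l}\le\frac{k^2g}{Q^2}+\frac{k^3g^2}{Q^4}. \]
Each value $g<2Q$ occurs for $\lesssim Q^2/g^2$ pairs $(q,q')$. Therefore
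\[ E(\cT)\lesssim m^2\Big(\frac{k^2\log(2Q)}{Q^2}+\frac{k^3}{Q^3}\Big)\lesssim\frac{m^2k^3}{Q^3}\asymp\frac{k^3m^5}{n^3}.\qedhere \]
\end{proof}

In this example the translates lie entirely in $\cP=\cS+\cT$. We do not know whether \eqref{main} remains sharp when each translate has only a small fraction of its points in $\cP$. For instance, if $|\cP|,|\cT|\lesssim n$, $|\cS|\lesssim n^{1/3}$ and there are $\delta n^{4/3}$ incidences, then \eqref{main} gives $E(\cT)\gtrsim\delta^6n^3$, while Proposition~\ref{sharp} with $m=\delta n$ has $E(\cT)\asymp\delta^5n^3$.

Next we show that the rank in Theorem~\ref{ST} must grow like $\log K$. Incidence configurations over number fields appear in work of Guth and Silier \cite{GS} and Currier \cite{Cur}. As in the recent lower bounds for unit distances (see \cite{Saw}), we use fields of large degree and small discriminant.

\begin{prop}\label{rank}
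There are an absolute constant $c>0$ and arbitrarily large $K$ for which the following holds. For a sequence of $n\to\infty$, there are sets satisfying the hypotheses of Theorem~\ref{ST} such that each coset of a subgroup of rank at most $c\log K$ contains only $o(n)$ elements of $\cT$.
\end{prop}

\begin{proof}
There are an absolute constant $C_2\ge1$ and totally real number fields of arbitrarily large degree $d$ with discriminant $\Delta\le C_2^d$ \cite{Mar}. Let $\mathcal{O}\subset\R$ be the ring of integers of such a field, and let $\mathcal{O}_R$ be the set of its elements whose conjugates all lie in $[-R,R]$. As $R\to\infty$ we have $|\mathcal{O}_R|=(1+o(1))(2R)^d\Delta^{-1/2}$. Take
\[ \cS=\{(x,x^2):x\in\mathcal{O}_R\},\qquad\cT=\mathcal{O}_R\times\mathcal{O}_{R^2},\qquad\cP=\mathcal{O}_{2R}\times\mathcal{O}_{2R^2}, \]
and $n=|\cP|$. Then $\cS+\cT\subset\cP$, and
\[ \frac{|\cS|}{n^{1/3}}\to2^{-d/3}\Delta^{-1/6},\qquad\frac{|\cS||\cT|}{n^{4/3}}\to2^{-7d/3}\Delta^{-1/6}. \]
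So the hypotheses hold with $K=(6C_2)^d$ once $R$ is large.

Fix a basis of $\mathcal{O}^2\cong\Z^{2d}$, and suppose that $\cT'\subset\cT$ lies in a coset of a subgroup of rank less than $2d$. Some basis vector $v$ has no nonzero multiple in this subgroup, so the sets $\cT'+jv$ with $j\in\Z$ are disjoint. They lie in $\cP$ for $0\le j\le c'R$, where $c'>0$ depends only on the basis. Hence $|\cT'|\le n/(c'R)=o(n)$.
\end{proof}

Finally, the assumption $|\cS|\lesssim n^{1/3}$ cannot be relaxed if we want $\gtrsim n$ vectors in a progression of dimension $\lesssim1$ and size $\lesssim n$. That conclusion forces $E(\cT)\gtrsim n^3$, which fails in the next example as soon as $\ell\to\infty$.

\begin{prop}
Let $1\le\ell\le k$ be integers and $n=2k^3$. There are sets $\cP,\cT$ of size at most $n$ and a strictly convex set $\cS$ of size $2\ell k$ with $I(\cP,\cS,\cT)\gtrsim n^{4/3}$ and $E(\cT)\lesssim n^3/\sqrt\ell$.
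\end{prop}

\begin{proof}
With all variables ranging over positive integers, let $\cS=\{(x,x^2):x\le2\ell k\}$ and
\[ \cT=\{(-\ell u,\,2\ell v-\ell^2u^2):u\le k,\ v\le k^2\},\qquad\cP=\{(x,\,x^2+2\ell y):x\le k,\ y\le2k^2\}. \]
The translate indexed by $(u,v)$ contains the $k$ points of $\cP$ with $y=ux+v$, so there are at least $k^4$ incidences. The difference of the vectors indexed by $(u,v)$ and $(u',v')$ determines $h=u-u'$ and $2(v-v')-\ell h(u+u')$. If $|h|\ge k/\sqrt\ell$, this confines $u+u'$ to an interval of length $4k/\sqrt\ell$, so the difference has $\lesssim n/\sqrt\ell$ representations. Only $\lesssim n^2/\sqrt\ell$ pairs of vectors have $|h|<k/\sqrt\ell$. Each kind of pair therefore contributes $\lesssim n^3/\sqrt\ell$ to $E(\cT)$.
\end{proof}

\section*{Correction to Theorem~\ref{ST}(iii)}

As printed, Theorem~\ref{ST}(iii) and Theorem~\ref{frei} overstate the bound on the number of translates. The proved statement is that $A$ is covered by at most $e^{CL}$ translates of a \emph{convex} progression, and hence by at most $e^{CL\log(2+L)}$ translates of a generalized arithmetic progression, each of dimension at most $CL$ and size at most $e^{CL}n$. This follows from \cite{Rag} and the discrete John argument given directly after Theorem~\ref{frei}. The subsequent attempt to avoid the extra factor, ending with Lemma~\ref{greedy}, does not achieve this and is not used. No other result is affected.

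\end{document}
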